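# Constant mean curvature foliations of almost-Fuchsian manifolds with principal curvatures at most 4/5

Claude

*Autonomous unpublished manuscript*

**Abstract.** Thurston conjectured that a quasi-Fuchsian manifold is foliated by closed constant mean curvature (CMC) surfaces if it contains a minimal surface with principal curvatures in $(-1,1)$. We prove this for principal curvatures in $[-4/5,4/5]$, in every genus. The best previous result required the second fundamental form to have $C^1$ norm below a constant no larger than $7\cdot10^{-6}$. We also show that the conjecture becomes false if $1$ is replaced by any larger number.

## 1. Introduction

Let $M$ be a quasi-Fuchsian manifold. Let $\Sigma\to M$ be a minimal immersion of a closed oriented surface that is a homotopy equivalence, and let $\lambda(\Sigma)$ be the maximum of its principal curvatures. A *CMC foliation* of $M$ is a diffeomorphism $\Sigma\times\mathbb R\to M$ whose slices have constant mean curvature.

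If $\lambda(\Sigma)<1$, then $M$ is called *almost-Fuchsian*. Uhlenbeck [U] proved that in this case the normal exponential map is a diffeomorphism $\Sigma\times\mathbb R\to M$. We write $r$ for the signed distance to $\Sigma$.

### Previous results

Wang [W1] asserted that every almost-Fuchsian manifold has a unique CMC foliation. His argument is incomplete. For example, it deduces a gradient bound from parabolic regularity for an equation that is not uniformly parabolic without such a bound. The later literature [HW, CMS, HLZ] treats the statement as an open problem, attributed to Thurston. The established results are the following.

- Mazzeo and Pacard [MP]: the ends of every quasi-Fuchsian manifold have CMC foliations.
- Choudhury, Mazzoli and Seppi [CMS]: the conjecture holds in some unquantified neighbourhood of the Fuchsian locus.
- Huang, Lin and Zhang [HLZ]: it holds if the second fundamental form satisfies $\|A_\Sigma\|_{C^1}\le\epsilon$, for a certain constant $\epsilon\le 7\cdot10^{-6}$.
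- Wang [W1] and Huang and Wang [HW]: some quasi-Fuchsian manifolds have no CMC foliation. These constructions give no upper bound on $\lambda$.

### New results

For a surface with unit normal $\nu$ we put $A=\bar\nabla\nu$ and $H=\frac12\operatorname{tr}A$. The surface is *strictly stable* if the Jacobi operator $L=-\Delta-|A|^2+2$ is positive definite on all functions.

**Theorem A.** *Suppose $\lambda(\Sigma)\le4/5$. Then there is a diffeomorphism*
$$\Sigma\times(-1,1)\to M,\qquad (x,H)\mapsto(x,u_H(x)),$$
*such that the graph of $u_H$ has constant mean curvature $H$. Each leaf is strictly stable, and its normal makes an angle less than $\pi/4$ with $\partial_r$.*

*Every closed connected embedded CMC surface that separates the two ends of $M$, of any genus, is one of these leaves. In particular the CMC foliation is unique.*

**Theorem B.** *For every $\varepsilon>0$ there is a pair $(M,\Sigma)$ as above with $\lambda(\Sigma)<1+\varepsilon$ such that $M$ has no CMC foliation, monotone or not.*

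So the optimal curvature threshold for the existence of a CMC foliation lies in $[4/5,1]$. We do not settle the range $4/5<\lambda<1$.

Theorem A is proved by continuity in $H$. Height barriers and the angle function also appear in [W1, HLZ]. The new ingredients are a bound on $\nabla A_\Sigma$ in terms of $\lambda$ alone (§3), an angle estimate valid for all $H$ (§4), and a proof that the angle bound by itself forces strict stability (§5). Theorem B is proved in §7.

We use the comparison principle in the following form. If $S_1$ and $S_2$ are tangent at a point with common normal $\nu$, and $S_1$ lies on the side of $S_2$ into which $\nu$ points, then $H_1\le H_2$ at that point.

## 2. The equidistant surfaces

In §§2–6, $g$ is the metric of $\Sigma$ and $B$ is its shape operator. The eigenvalues of $B$ are $\pm a$, with $0\le a\le m:=4/5$. By [U], the metric of $M$ is
$$dr^2+g_r,\qquad g_r=g(E\cdot,E\cdot),\qquad E=\cosh r+\sinh r\,B .$$

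Let $N=\partial_r$ and $\mathcal S=\bar\nabla N$. On horizontal vectors $\mathcal S=E^{-1}\partial_rE$, with eigenvalues $\tanh(r\pm\operatorname{artanh}a)$. Put $J=\det E=\cosh^2r-a^2\sinh^2r$. The level sets of $r$ have mean curvature
$$h=\frac{\partial_rJ}{2J}=\frac{(1-a^2)\tanh r}{1-a^2\tanh^2r}=\tanh\big(r-\operatorname{artanh}(a^2\tanh r)\big).$$
This is increasing in $r$, and nonincreasing in $a$ when $r\ge0$.

Fix $H\in[0,1)$. Let $r_1=\operatorname{artanh}H$ and $r_2$ be the solutions of $h=H$ for $a=0$ and $a=m$ respectively. On each normal geodesic, $h=H$ at exactly one height $r_*$, and $r_*\in[r_1,r_2]$. Comparison at the highest and lowest points shows that every graph of constant mean curvature $H$, with upward normal, lies in the slab
$$r_1\le r\le r_2. \tag{1}$$

The width of the slab is $r_2-r_1=\operatorname{artanh}(m^2T)$, where $T=\tanh r_2$ solves $9T/(25-16T^2)=H$. We have $T<5/6$ if $H\le1/2$, and $T<0.932$ if $H\le3/4$. Hence
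$$r_2-r_1<d:=\begin{cases}0.60,&0\le H\le1/2,\\ 0.69,&1/2<H\le 3/4,\\ 0.76,&3/4<H<1.\end{cases}\tag{2}$$
We write $r_0=(r_1+r_2)/2$.

In the slab, on horizontal vectors,
$$-\frac45+\frac{9H}{25}\le\frac{5H-4}{5-4H}\le\mathcal S\le1,\qquad \operatorname{tr}\mathcal S\ge0. \tag{3}$$

We also need $\bar\nabla\mathcal S$. For horizontal $X,Y,Z$,
$$\begin{aligned}
(\bar\nabla_X\mathcal S)(Y,Z)&=g((\nabla_XB)Y,Z),\\
(\bar\nabla_X\mathcal S)(Y,N)&=-\langle\mathcal S^2X,Y\rangle,\\
(\bar\nabla_N\mathcal S)(Y,Z)&=\langle(1-\mathcal S^2)Y,Z\rangle,
\end{aligned}\tag{4}$$
and the components with at least two entries $N$ vanish.

The second line follows from $\mathcal S(\cdot,N)=0$, and the third is the Riccati equation. For the first, $E$ is a Codazzi tensor, so the Levi-Civita connection of $g_r$ is $E^{-1}\circ\nabla\circ E$. Since $\mathcal S$ commutes with $E$, the left side equals $g((\nabla_X\mathcal S)EY,EZ)$. Finally, $\mathcal S=\coth r-E^{-1}/\sinh r$ for $r\neq0$, which gives $\nabla_X\mathcal S=E^{-1}(\nabla_XB)E^{-1}$.

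## 3. A derivative bound on the minimal surface

Identify $T\Sigma$ with $\mathbb C$ by an oriented $g$-orthonormal frame. The tensors $B$ and $\nabla B$ are symmetric and trace-free, so
$$g(BY,Z)=\operatorname{Re}(bYZ),\qquad g((\nabla_XB)Y,Z)=\operatorname{Re}(\gamma XYZ),$$
where $b$ is a quadratic differential with $|b|=a$ and $\gamma$ is a cubic differential. The next lemma is a P-function argument in the style of Payne and Modica.

**Lemma 1.** $|\gamma|^2\le\frac{17}4(m^2-a^2)$.

*Proof.* Put $s=a^2$. The Gauss curvature is $K=-1-s$. Let $D=\nabla_1-i\nabla_2$ and $\bar D=\nabla_1+i\nabla_2$. On differentials of degree $n$, $\bar DD-D\bar D=2nK$.

The Codazzi equation says $\bar Db=0$, and $Db=2\gamma$. Hence
$$Ds=2\gamma\bar b,\qquad\bar D\gamma=2Kb,\qquad D\bar D\gamma=4(K-s)\gamma,$$
and therefore
$$\Delta s=4|\gamma|^2+4Ks,\qquad \Delta|\gamma|^2=|D\gamma|^2+4K^2s+(14K-8s)|\gamma|^2 .$$

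Take $\omega$ slightly larger than $m^2$, and let $C=\max|\gamma|^2/(\omega-s)$. Suppose $C\ge17/4$. At a point realizing $C$, the function $Z=|\gamma|^2+Cs$ has a maximum and $\gamma\ne0$. There
$$0=DZ=\bar\gamma D\gamma+2(K+C)\gamma\bar b,$$
so $|D\gamma|^2=4(K+C)^2s$. Substituting this and $|\gamma|^2=C(\omega-s)$ gives
$$0\ge\frac{\Delta Z}{2C}=(2C-7)\omega+(1-11\omega)s+5s^2+\frac4Cs(1+s)^2 .$$

The right side is increasing in $C\ge17/4$, because $s<\omega<1$. For $C=17/4$ and $\omega=16/25$ it is at least $0.96-5.1s+6.88s^2$, a quadratic with negative discriminant. It therefore stays positive on $[0,m^2]$ when $\omega$ is close to $m^2$, a contradiction.

So $C<17/4$. Let $\omega\downarrow m^2$. ∎

**Lemma 2.** *Let $X_1,X_2$ be a $g_r$-orthonormal horizontal frame. Let $c,\sigma\ge0$ satisfy $c^2+\sigma^2=1$ and $\sigma^2\le1/2$. Put*
$$\mathcal T=c^2(\bar\nabla_{X_1}\mathcal S)(X_1,X_1)+(\bar\nabla_{X_2}\mathcal S)(X_2,X_1).$$
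*Then $\sigma|\mathcal T|<0.85$.*

*Proof.* By (4), $\mathcal T=\operatorname{Re}\big(\gamma X_1(c^2X_1^2+X_2^2)\big)$. Let $p\ge q$ be the eigenvalues of $E^{-2}$. As complex numbers, $X_1$ and $X_2$ satisfy $|X_1|^2+|X_2|^2=p+q$ and $|X_1^2+X_2^2|=p-q$. Thus
$$|c^2X_1^2+X_2^2|\le c^2(p-q)+\sigma^2(p+q-|X_1|^2)\le p-\sigma^2|X_1|^2 .$$
With $t=\sigma|X_1|$, we get $\sigma|\mathcal T|\le|\gamma|\,t(p-t^2)\le\frac2{3\sqrt3}|\gamma|p^{3/2}$.

Now $p\le(1-a^2)^{-1}$, and by calculus $(m^2-a^2)(1-a^2)^{-3}\le\frac4{27}(1-m^2)^{-2}$. Lemma 1 gives
$$\sigma|\mathcal T|\le\frac4{27}\cdot\frac{\sqrt{17}}2\cdot\frac{25}9<0.85 .\qquad∎$$

## 4. The angle estimate

Let $S$ be a smooth graph of constant mean curvature $H\in[0,1)$, with upward normal $\nu$. Write
$$\Theta=\langle\nu,N\rangle=c=\cos\theta,\qquad\sigma=\sin\theta .$$
At a point of $S$ choose an orthonormal horizontal frame $X_1,X_2$ with $\nu=cN-\sigma X_1$. Then $e_1=cX_1+\sigma N$ and $e_2=X_2$ form an orthonormal frame of $S$. Put
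$$x=\mathcal S(X_1,X_1),\qquad y=\mathcal S(X_1,X_2),\qquad z=\mathcal S(X_2,X_2).$$

In this section $\nabla$ and $\Delta$ refer to $S$. We have $\nabla r=\sigma e_1$, $\operatorname{Hess}r=\mathcal S|_{TS}-cA$, and
$$d\Theta=\mathcal S(\cdot,\nu)+A(\cdot,\nabla r).$$
Where $\sigma>0$, this gives
$$\theta_1=cx-A_{11},\qquad\theta_2=y-A_{12},\qquad\Delta r=c\theta_1+r_{22},\qquad r_{22}=z-cA_{22}. \tag{5}$$

**Lemma 3.** *Where $\sigma>0$,*
$$\Delta\Theta=-\sigma\mathcal T+\sigma^2\mathcal E-c\theta_1^2-2c\theta_2^2-\frac{r_{22}^2}c,$$
*with $\mathcal E=c(2x^2+3y^2-1)+z^2/c-2Hx$.*

*Proof.* Since $\operatorname{div}A=0$,
$$\Delta\Theta=\sum_i(\bar\nabla_{e_i}\mathcal S)(e_i,\nu)-2H\mathcal S(\nu,\nu)+2\langle\mathcal S|_{TS},A\rangle-c|A|^2 .$$
By (4), the sum equals
$$-\sigma\mathcal T-c(x^2+2y^2+z^2)+c\sigma^2(3x^2+3y^2-1).$$
Also $\mathcal S(\nu,\nu)=\sigma^2x$ and $\langle\mathcal S|_{TS},A\rangle=c^2xA_{11}+2cyA_{12}+zA_{22}$. Now use (5) to complete the squares:
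$$\begin{aligned}
-cx^2+2c^2xA_{11}-cA_{11}^2&=-c\theta_1^2-c\sigma^2x^2,\\
-2cy^2+4cyA_{12}-2cA_{12}^2&=-2c\theta_2^2,\\
-cz^2+2zA_{22}-cA_{22}^2&=(\sigma^2z^2-r_{22}^2)/c .\qquad∎
\end{aligned}$$

**Lemma 4.** *Where $\sigma^2\le1/2$, we have $d^2(-\sigma\mathcal T+\sigma^2\mathcal E)<0.78$.*

*Proof.* Let $k=\min\{0,(5H-4)/(5-4H)\}$. By (3), $(\mathcal S-k)(1-\mathcal S)\ge0$ and $\mathcal S^2\le1$. Hence $x^2+y^2\le(1+k)x-k$ and $y^2+z^2\le1$. Therefore
$$\mathcal E\le\frac{\sigma^2}c+2c\big((1+k)x-k\big)-2Hx .$$
The right side is affine in $x\in[k,1]$, so
$$\sigma^2\mathcal E\le\frac{\sigma^4}c+\mu,\qquad\mu=\max\{2\sigma^2(c-H),\ 2\sigma^2(ck^2+H|k|)\}.$$

For $\sigma^2\le1/2$, both $\sigma^4/c$ and $\sigma^2c$ are at most $1/(2\sqrt2)<0.354$. Also $\sigma^2\le2(1-c)$. So the first entry of $\mu$ is at most $\min\{1/\sqrt2,(1-H)^2\}$, and the second is at most $k^2/\sqrt2+H|k|$. Moreover $H|k|\le1/4$, since
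$$5-4H-4H(4-5H)=5(2H-1)^2\ge0 .$$

By Lemma 2, $-\sigma\mathcal T+\sigma^2\mathcal E\le1.204+\mu$. The three cases of (2) give:

| Range of $H$ | Bound on $-k$ | Bound on $\mu$ | $d$ | Bound on $d^2(1.204+\mu)$ |
|---|---|---|---|---|
| $[0,1/2]$ | $4/5$ | $0.71$ | $0.60$ | $0.690$ |
| $(1/2,3/4]$ | $1/2$ | $0.43$ | $0.69$ | $0.778$ |
| $(3/4,1)$ | $1/8$ | $0.14$ | $0.76$ | $0.777$ |

This proves the lemma. ∎

**Proposition 5.** *If $\Theta\ge1/\sqrt2$ on $S$, then $\Theta>1/\sqrt2$ on $S$.*

*Proof.* Put $v=1-\Theta$, $v_0=1-1/\sqrt2$ and $\xi=2(r-r_0)/d$. Then $0\le v\le v_0$, and $|\xi|<1$ by (1) and (2). Consider
$$\Psi=v^{3/2}+v_0^{3/2}\xi^2 .$$
Suppose $v=v_0$ somewhere. Then $\max\Psi\ge v_0^{3/2}$. At a maximum point we can therefore write $v=v_0t^2$, with $0<t\le1$ and $\xi^2\ge1-t^3$. In particular $\sigma>0$ there, and $\Psi$ is smooth nearby.

The equation $\nabla\Psi=0$ gives $\theta_2=0$ and $\frac32\sqrt v\,\theta_1=-4v_0^{3/2}\xi/d$. Put $\Lambda=16v_0^2/(3d^2)$. Then
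$$\theta_1^2=\frac{4\Lambda\xi^2}{3t^2}\ge\frac{4\Lambda}3(t^{-2}-t)\ge4\Lambda(1-t).$$

Divide the inequality $\Delta\Psi\le0$ by $\frac32\sqrt v$ and use $\sigma^2=(1+c)v$. This gives
$$\Delta\Theta\ge\frac{1+c}2\theta_1^2+\Lambda(1+c)t-\theta_1\Delta r .$$
Apply Lemma 3, (5), and the inequality $r_{22}^2/c-\theta_1r_{22}\ge-c\theta_1^2/4$. We obtain
$$\begin{aligned}
-\sigma\mathcal T+\sigma^2\mathcal E&\ge\frac{2+c}4\theta_1^2+\Lambda(1+c)t\\
&\ge\Lambda\big[(2+c)(1-t)+(1+c)t\big]\\
&\ge\Lambda\Big(1+\frac1{\sqrt2}\Big)=\frac{8v_0}{3d^2}>\frac{0.781}{d^2}.
\end{aligned}$$
This contradicts Lemma 4. ∎

## 5. Stability

**Proposition 6.** *A graph $S=\{r=u\}$ of constant mean curvature $H\in[0,1)$ with $\Theta\ge1/\sqrt2$ is strictly stable.*

*Proof.* We use Legendre's device of adding a null term to the second variation. Primes denote $\partial_r$.

*Step 1: reduction to a pointwise inequality.* The function $u$ is a critical point of $\int_\Sigma F(u,du)\,dA_g$, where, suppressing the base point,
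$$F(r,\zeta)=J\sqrt{1+|\zeta|_{g_r}^2}-2H\int_0^rJ .$$
The second variation in a direction $\psi$ is $Q=\int_S\phi L\phi$, with $\phi=\Theta\psi$.

Let $\beta(r)$ be a $C^1$ function. The first variation in the direction $\beta(u)\psi^2$ is zero. Adding it gives
$$Q=\int_\Sigma\Big[F_{\zeta\zeta}(d\psi,d\psi)+2\psi(F_{\zeta r}+\beta F_\zeta)(d\psi)+\psi^2\big(F_{rr}+\beta F_r+\beta'F_\zeta(du)\big)\Big]dA_g .$$

In the frame $X_1,X_2$ of §4 we have $du=(\sigma/c,0)$. Write $d\psi=(\psi_1,\psi_2)$. We use
$$J'=(x+z)J,\qquad J''=2(1+xz-y^2)J,$$
$$(|\zeta|^2)'=-2\mathcal S(\zeta,\zeta),\qquad(|\zeta|^2)''=6|\mathcal S\zeta|^2-2|\zeta|^2 .$$
These give
$$\begin{aligned}
F_\zeta(d\psi)&=J\sigma\psi_1,\\
F_{\zeta\zeta}(d\psi,d\psi)&=J(c^3\psi_1^2+c\psi_2^2),\\
F_{\zeta r}(d\psi)&=J\sigma\big((z-c^2x)\psi_1-2y\psi_2\big),\\
cF_r/J&=x+z-\sigma^2x-2Hc,\\
cF_{rr}/J&=J''/J-2Hc(x+z)+\sigma^2(c^2x^2-2xz+3y^2-1).
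\end{aligned}$$

Completing the squares in $\psi_1$ and $\psi_2$ yields $Q\ge\int_\Sigma(J/c)\,\mathcal P\,\psi^2\,dA_g$, where
$$\mathcal P=\frac{\varphi'+\beta\varphi}J+\sigma^2(\beta'-\mathcal R),\qquad\varphi=J'-2HJ,$$
$$\mathcal R=1+y^2-\beta x+\frac{(z+\beta)^2}{c^2}-\frac{2H(x+z+\beta)}{1+c}.$$
It suffices to choose $\beta$ so that $\mathcal P>0$.

*Step 2: the choice of $\beta$.* Put $\rho=r-r_0$, so that $|\rho|<0.38$ in the slab. Let
$$\beta=\frac{25\rho}{8-20|\rho|}.$$
This function is $C^1$, has the sign of $\rho$, and satisfies
$$|\beta|+\frac54=\frac1{2(2/5-|\rho|)},\qquad\beta'=2\Big(|\beta|+\frac54\Big)^2 .$$
Use $c^2\ge1/2$, $y^2+z^2\le1$ and (3). They give
$$\mathcal R\le3+2\beta^2+\beta\Big(4z-x-\frac{2H}{1+c}\Big)\le3+2\beta^2+5|\beta|<\beta' .$$
For the middle inequality when $\beta<0$, note that $x-4z+\frac{2H}{1+c}\le1+\frac{16}5-\frac{36}{25}H+\frac65H<5$.

*Step 3: $\varphi'+\beta\varphi>0$.* We have
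$$\varphi'=2(1-a^2)(\cosh2r-H\sinh2r)>0,\qquad|\varphi''|\le2\varphi' .$$
The only zero of $\varphi=2J(h-H)$ is $r_*\in[r_1,r_2]$.

There is nothing to prove unless $\beta\varphi<0$. In that case $r$ lies between $r_0$ and $r_*$, so $\ell=|r-r_*|<2/5-|\rho|$. Hence $|\beta|<1/(2\ell)$. Since $\ell<2/5$,
$$|\varphi(r)|\le\frac{e^{2\ell}-1}2\varphi'(r)\le2\ell\,\varphi'(r).$$
So $|\beta\varphi|<\varphi'$, and $\mathcal P>0$. ∎

## 6. Proof of Theorem A

**Existence.** The graph $u_0=0$ is strictly stable. The implicit function theorem gives a unique smooth family $u_H$ of CMC graphs near it, for $H$ near $0$. Continue this family to a maximal interval $[0,H_1)$, with $H_1\le1$, on which $\Theta>1/\sqrt2$.

Every member is strictly stable by Proposition 6. Differentiating in $H$ gives $L(\Theta\,\partial_Hu_H)=2$. Since the first eigenvalue of $L$ is positive, the maximum principle gives $\partial_Hu_H>0$.

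Suppose $H_1<1$. By (1) and the angle bound, the $u_H$ are bounded in $C^1$. Their equations are therefore uniformly elliptic. The Hölder gradient and Schauder estimates [GT, Chapters 13 and 6] then bound all derivatives.

By monotonicity, $u_H$ converges smoothly as $H\uparrow H_1$ to a CMC graph with $\Theta\ge1/\sqrt2$. By Propositions 5 and 6, this graph has $\Theta>1/\sqrt2$ and is strictly stable. The implicit function theorem extends the family past $H_1$, a contradiction. So $H_1=1$.

Reversing the sign of $r$ treats $H<0$. The two families join smoothly at $0$ by local uniqueness. We have $\partial_Hu_H>0$, and $u_H\to\pm\infty$ as $H\to\pm1$ by (1). Hence $(x,H)\mapsto(x,u_H(x))$ is a diffeomorphism.

**Uniqueness.** Let $\mathcal H:M\to(-1,1)$ assign to each point the mean curvature of its leaf. Let $S'$ be a closed connected embedded surface separating the ends. Suppose it has constant mean curvature $H'$ for the normal pointing towards the upper end.

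At the maximum and minimum of $\mathcal H|_{S'}$, the surface $S'$ touches a leaf from below and from above respectively. The normals agree at these points because $S'$ separates the ends. Comparison gives
$$\max_{S'}\mathcal H\le H'\le\min_{S'}\mathcal H .$$
So $S'$ is a leaf. ∎

## 7. Proof of Theorem B

Notation in this section is independent of §§2–6. We first show that a limit set close to a tightly wound logarithmic spiral obstructs CMC foliations. We then construct such limit sets with $\lambda$ close to $1$.

The use of a barrier together with two overlapping caps comes from [W1, HW], where the barrier idea is credited to Thurston. Closed geodesics with large twisting were used in [W2] to produce several minimal surfaces.

### 7.1. An obstruction

For small $\delta\ge0$, consider the arch in the $(x,z)$ half-plane given by
$$|x|=\int_z^{\sqrt{1+\delta}}\frac{t^2-\delta}{\sqrt{1-(t^2-\delta)^2}}\,dt,\qquad0\le z\le\sqrt{1+\delta}. \tag{6}$$
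It is a smooth embedded arc with two distinct endpoints on $z=0$. Its Euclidean curvature is $2z$, and its inward unit normal $\hat\nu$ satisfies $\hat\nu(z)=\delta-z^2$.

For a metric $z^{-2}\hat g$, mean curvatures are related by
$$H=z\hat H-\hat\nu(z). \tag{7}$$
So the product of the arch with the $y$-axis has $H=-\delta$ in the metric $z^{-2}(dx^2+dy^2+dz^2)$, for the inward normal.

For $p>0$ and $\zeta\in\mathbb C^*$, put $\vartheta_p(\zeta)=\arg\zeta-p\log|\zeta|\in\mathbb R/2\pi\mathbb Z$.

**Lemma 7.** *There are $p_0>1$ and $\eta\in(0,1)$ with the following property. Let $\Gamma$ be a quasi-Fuchsian closed surface group containing $\tau:\zeta\mapsto e^{(1+ip)\ell}\zeta$, where $\ell>0$ and $|p-p_0|<\eta$. Suppose that the two components of its domain of discontinuity satisfy*
$$\{\vartheta_p=0\}\subset\Omega_-,\qquad\{|\vartheta_p|\ge\eta\}\subset\Omega_+ .$$
*Then $\mathbb H^3/\Gamma$ has no CMC foliation.*

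*Proof. The barrier.* In Fermi coordinates about the axis of $\tau$, the metric is $d\rho^2+\cosh^2\!\rho\,dl^2+\sinh^2\!\rho\,d\phi^2$. Put
$$x=\phi-pl,\qquad y=p\phi,\qquad z=p/\sinh\rho .$$
Then $x$, taken modulo $2\pi$, extends $\vartheta_p$. The metric becomes $z^{-2}\hat g_p$, where
$$\hat g_p=\frac{dz^2}{1+z^2/p^2}+\Big(1+\frac{z^2}{p^2}\Big)\Big(dx-\frac{dy}p\Big)^2+dy^2 .$$
As $p\to\infty$, this converges smoothly to the Euclidean metric, uniformly for bounded $z\ge0$.

Fix a small $\delta>0$. Dilate and translate (6) to an arch $\mathcal A$ with endpoints $(0,0)$ and $(2\pi,0)$. By (7) we can choose $p_0$ so that, for $p\ge p_0-1$, the surface $\{(x,z)\in\mathcal A\}$ has $H\le-\delta/2$ for the inward normal.

*The caps.* For a closed round disc $D\subset\mathbb C$ and $|t|<1$, take the open Euclidean ball whose boundary contains $\partial D$ and whose centre has height $t$ times its radius. Let $C_t(D)$ be its intersection with the upper half-space. The boundary of $C_t(D)$ has $H=-t$ for the inward normal.

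Take two small discs tangent to the spiral $\{\vartheta_{p_0}=0\}$ at $\zeta=1$, on opposite sides. Their caps $C_{\delta/2}$ overlap. Shrink the discs slightly to discs $D_\pm$ whose caps still overlap. For small $\eta$ and $|p-p_0|<\eta$, there is a branch $x_{\rm loc}\in(-\pi,\pi)$ of $x$ on a neighbourhood of both caps, with $\pm x_{\rm loc}\ge\eta$ on $D_\pm$. This fixes $\eta$.

*A leaf with $H\le-\delta/2$.* Suppose a CMC foliation exists. Let $F:\mathbb H^3\to\mathbb R$ be the lift of its parameter, with the sign chosen so that $F\to\pm\infty$ at $\Omega_\pm$. Let $t_1$ be the maximum of $F$ on the axis, and put $U=\{F>t_1\}$.

The set $U$ is simply connected and misses the axis. So $x$ has a continuous real branch $\tilde x$ on $U\cup\Omega_+$. On $\Omega_+$ this branch omits $2\pi\mathbb Z$, so we may normalize it to take values in $(0,2\pi)$ there. It is then $\tau$-invariant.

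Let $\Pi$ be the set of points of $U$ with $(\tilde x,z)\in\mathcal A$. The connected set $U$ contains points under the arch, near $\Omega_+$. It also contains points arbitrarily near the axis, where $z$ is large. Hence $\Pi\ne\emptyset$.

For $t>t_1$, the function $z$ is bounded away from $0$ on the closed set $\Pi\cap\{F\ge t\}$. Otherwise, after applying powers of $\tau$, this set would accumulate on $\{\vartheta_p=0\}\subset\Omega_-$, where $F\to-\infty$. So the set is compact modulo $\tau$, and $F|_\Pi$ attains a maximum $t_0>t_1$.

The connected set $\{F>t_0\}$ misses $\Pi$, so it lies under the arch. Comparison at the maximum point shows that the leaf $\{F=t_0\}$ has mean curvature at most $-\delta/2$, for the normal in the direction of $\nabla F$.

*The contradiction.* For $t$ near $-1$, the caps $C_t(D_\pm)$ lie in $\{F>t_0\}$. By comparison, they cannot touch the leaf for the first time at any $t<\delta/2$. Thus $C_{\delta/2}(D_\pm)\subset U$.

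The boundary values on $D_\pm$ give $\tilde x=x_{\rm loc}$ on one cap and $\tilde x=x_{\rm loc}+2\pi$ on the other. This is impossible, because the caps overlap. ∎

### 7.2. A minimal disc bounded by two nearby spirals

We use the classical helicoidal minimal surfaces; see [R], and also [NSS, §3]. For $b\in\mathbb C$ near $1$, define on the $(s,y)$-plane
$$G=\cosh^2s+|b|^2\sinh^2s,\qquad g_b=ds^2+G\,dy^2,$$
$$w=\int_0^sG^{-1/2}+iy,\qquad q=b\,dw^2 .$$
The curvature of $g_b$ is $-1-|b|^2/G^2$. So $g_b$ and $\operatorname{Re}q$ are the fundamental forms of a complete minimal immersion $X_b$ into $\mathbb H^3$, with principal curvatures $\pm|b|/G$. Translation in $y$ is induced by a Killing field $V_b$.

The curve $s\mapsto X_b(s,0)$ has curvature $O(e^{-2|s|})$, uniformly in $b$. Its frame equation is thus an exponentially decaying perturbation of that of a geodesic. Each half therefore stays at bounded distance from a unit-speed geodesic ray. With a fixed initial frame, the endpoints $\xi_\pm(b)$ depend continuously on $b$.

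For $b=1$, the surface is the product of the arch (6), with $\delta=0$, and a line. Indeed, on that surface $z^{-2}=\cosh2s$. So $V_1$ is a Euclidean translation field perpendicular to the segment from $\xi_-$ to $\xi_+$. Regarding $V_b$ as a holomorphic vector field on the sphere, we get
$$\int_{\xi_-}^{\xi_+}\frac{d\zeta}{V_b}\longrightarrow i\kappa\quad\text{as }b\to1,\qquad\kappa\in\mathbb R\setminus\{0\}. \tag{8}$$

A Killing field with value $e$ and angular velocity $\omega$ at a point has squared complex translation length $|e|^2-|\omega|^2+2i\langle e,\omega\rangle$. Along the geodesic $s=0$ of the surface, this equals $1-|b|^2\pm2i\operatorname{Im}b$, the sign depending only on orientation conventions.

For small $t>0$ we can therefore choose $b$, with $b\to1$ as $t\to0$ and
$$|b|^2=1+t^2(p_0^2-1),\qquad|\operatorname{Im}b|=p_0t^2,$$
such that $V_b=t(1+ip_0)\zeta\partial_\zeta$ in a suitable Möbius coordinate. Since $\vartheta_{p_0}=\operatorname{Im}((1-ip_0)\log\zeta)$, (8) gives
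$$\vartheta_{p_0}(\xi_+)-\vartheta_{p_0}(\xi_-)=t(1+p_0^2)(\kappa+o(1)).$$
Fix $t$ so small that $|b|<1+\varepsilon$, $|b|^2\le4/3$ and, after a rotation,
$$\vartheta_{p_0}(\xi_\pm)=\pm\vartheta_0,\qquad0<|\vartheta_0|<\eta/2 .$$
Write $X=X_b$.

**Lemma 8.** *$X$ is a quasi-isometric embedding. Its boundary curve consists of $0$, $\infty$ and the two spirals $\vartheta_{p_0}=\pm\vartheta_0$.*

*Proof.* For $\pm s\ge0$, the point $X(s,y)$ is at uniformly bounded distance from the point with Fermi coordinates
$$\rho=|s|,\qquad l=ty+\log|\xi_\pm|,\qquad\phi=p_0l\pm\vartheta_0 .$$
The hyperbolic cosine of the distance between two such points is
$$\cosh(\rho-\rho')+\cosh\rho\cosh\rho'(\cosh\Delta l-1)+\sinh\rho\sinh\rho'(1-\cos\Delta\phi).$$

If $s$ and $s'$ have the same sign, then $\Delta\phi=p_0\Delta l$. The third term is then at most $p_0^2$ times the second.

If they have opposite signs, then $(\Delta l,\Delta\phi)$ stays away from $\{0\}\times2\pi\mathbb Z$. The expression is then comparable to $\cosh s\cosh s'\cosh(t\Delta y)$.

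In both cases it is comparable to the hyperbolic cosine of the distance in the hyperbolic metric $ds^2+t^2\cosh^2\!s\,dy^2$. That metric is bi-Lipschitz to $g_b$. The boundary curve is read off from the Fermi coordinates. ∎

### 7.3. Passing to closed surfaces

The coordinate $w$ identifies the domain of $X$ with a strip. Let $g_0$ be its complete hyperbolic metric and $\alpha=\{s=0\}$ its core geodesic. Write $g_b=e^{2v}g_0$. The Gauss equation is
$$\mathcal N_q(v):=-\Delta_{g_0}v-1+e^{2v}+|q|_{g_0}^2e^{-2v}=0 .$$

The norm $|q|_{g_0}$ is a constant multiple of $\cosh^{-2}\operatorname{dist}_{g_0}(\cdot,\alpha)$. Since $\int_s^\infty G^{-1/2}\sim G(s)^{-1/2}$ as $s\to\infty$, the function $v$ tends to $0$ far from $\alpha$. By elliptic estimates, so do its derivatives.

The linearization of $\mathcal N_q$ at $v$ is $e^{2v}L$, where $L$ is the Jacobi operator of $X$. For $f=1+G^{-1/2}$, direct computation gives
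$$Lf=2+2G^{-1/2}-2|b|^2G^{-2}-(|b|^2-1)G^{-3/2}\ge2-3(|b|^2-1)\ge1 . \tag{9}$$

**The quadratic differentials.** Choose a closed surface group acting on $(\mathbb H^2,g_0)$ for which $\alpha$ covers a simple closed geodesic, with stabilizer $\langle\tau\rangle$. Finitely generated subgroups of surface groups are separable [S]. So there are nested finite-index subgroups $\Gamma_n$ with intersection $\langle\tau\rangle$.

The distinct $\Gamma_n$-translates of $\alpha$ then have disjoint $R_n$-neighbourhoods, with $R_n\to\infty$. Let $W_n$ be this neighbourhood of $\alpha$. Consider the Poincaré series
$$q_n=\sum_{\gamma\in\langle\tau\rangle\backslash\Gamma_n}\gamma^*q .$$

The injectivity radii of the surfaces $\mathbb H^2/\Gamma_n$ are bounded below. By the mean value inequality, the terms at a point $o$ with $\operatorname{dist}(\gamma o,\alpha)\ge R$ have total norm at most
$$C\int_{\{\operatorname{dist}(\cdot,\alpha)\ge R-1\}/\langle\tau\rangle}|q|_{g_0}\,dA_{g_0}=O(e^{-R}).$$
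So $q_n-q\to0$ uniformly on $W_n$, and $q_n\to0$ uniformly outside $\Gamma_nW_n$.

**The metrics.** Cut off $v$ and $f-1$ in a band of unit width inside $\partial W_n$, and extend them $\Gamma_n$-invariantly, by zero elsewhere. This gives functions $v_n$ and $f_n\geq 1$ with $\mathcal N_{q_n}(v_n)\to0$ uniformly.

By (9), for large $n$ the linearization at $v_n$, applied to $f_n$, is bounded below by a fixed positive constant. Hence $v_n\pm\epsilon_nf_n$ are ordered super- and subsolutions for suitable $\epsilon_n\to0$. We obtain $\Gamma_n$-invariant solutions $\hat v_n$ of $\mathcal N_{q_n}=0$ with $\hat v_n-v_n\to0$ uniformly. By elliptic estimates this convergence also holds in $C^1$.

The data $(e^{2\hat v_n}g_0,\operatorname{Re}q_n)$ define equivariant minimal immersions $X_n:\mathbb H^2\to\mathbb H^3$. Their principal curvatures are at most $|b|+o(1)$, which is less than $1+\varepsilon$ for large $n$. We normalize them so that $X_n\to X$ locally uniformly.

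**The holonomy is quasi-Fuchsian.** Fix $R$. For large $n$, on every ball of radius $R$, the map $X_n$ is uniformly close, up to isometries, to a piece of $X$ or of a totally geodesic plane. By Lemma 8, $X_n$ sends geodesic segments of length $R$ to quasi-geodesics whose constants do not depend on $R$ or $n$.

In a Gromov hyperbolic space, a path that is a quasi-geodesic with given constants on all segments of a sufficiently large fixed length is a global quasi-geodesic, with uniform constants [CDP, Chapter 3]. So for large $n$ the $X_n$ are quasi-isometric embeddings with uniform constants.

Their holonomies are therefore faithful and convex cocompact, hence quasi-Fuchsian. Each $X_n$ descends to a minimal immersion $\Sigma_n\to M_n$ that is a homotopy equivalence. The boundary maps of the $X_n$ converge uniformly to that of $X$.

**Conclusion.** The holonomy of $\tau$ under $X_n$ converges to its holonomy under $X$. After conjugating by Möbius maps tending to the identity, it has the form $\zeta\mapsto e^{(1+ip_n)\ell_n}\zeta$ with $p_n\to p_0$.

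The function $\vartheta_{p_n}$ is invariant under this map. Uniform convergence on fundamental segments therefore shows that $\vartheta_{p_n}=\pm\vartheta_0+o(1)$ along the whole of the two arcs of the limit set joining $0$ to $\infty$.

For large $n$, the connected sets $\{\vartheta_{p_n}=0\}$ and $\{|\vartheta_{p_n}|\ge\eta\}$ thus miss the limit set. They contain $1$ and $-1$ respectively. The boundary curve of $X$ separates these two points, so the uniformly nearby boundary curve of $X_n$ does too.

Lemma 7 now shows that $M_n$ has no CMC foliation, while $\lambda(\Sigma_n)<1+\varepsilon$. This proves Theorem B. ∎
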